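\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\Db}{D^b_{\mathrm{coh}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
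\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}
\title[Weakly crepant resolutions of Gorenstein schemes]{Weakly crepant
categorical resolutions of Gorenstein schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a quasi-projective scheme over a field of characteristic
zero. We prove that $X$ has a weakly crepant categorical resolution,
proper over $X$, if and only if $X$ is Gorenstein. The resolution can be
chosen to be an equivalence over the smooth locus and, for projective
$X$, to be an admissible subcategory of the derived category of a smooth
projective scheme. The proof replaces the strict transform under a blowup
by a {\em d\'ecalage transform} of differential graded algebras, which
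preserves the Gorenstein condition. Our technical result describes the
effect of this transform on perfect complexes. Finitely many transforms
turn $X$ into the empty scheme, and the resolution is built by retracing
these steps.
\end{abstract}

\maketitle

\section{Introduction}
If $X$ is a variety with rational singularities and $\pi\colon Y\to X$
is a resolution, then $\pi^*$ embeds the perfect complexes on $X$ into
the derived category of $Y$. When $X$ is Gorenstein, the resolution is
crepant exactly when $\pi^*$ is right adjoint, as well as left adjoint,
to $\pi_*$. Crepant resolutions are rare. Kuznetsov \cite{Kuz} proposed
to allow an abstract smooth category in place of the derived category of
$Y$. Such a categorical resolution is called {\em weakly crepant} if the
two adjunctions hold.

Kuznetsov and Lunts \cite{KL} proved that in characteristic zero every
separated scheme of finite type has a categorical resolution. Their
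construction does not address crepancy, and weakly crepant resolutions
have been found one class of singularities at a time. Kuznetsov
\cite{Kuz} obtained them from Lefschetz decompositions of exceptional
divisors, for example for various cones over Fano varieties. Abuaf
treated Gorenstein rational singularities which have a wonderful
resolution, including determinantal varieties \cite{Ab1}, as well as
finite quotient singularities \cite{Ab2}. Nodes are studied in
\cite{CGG,KS}. Further examples come from Van den Bergh's noncommutative
crepant resolutions \cite{VdB}, which have been constructed for many
reductive quotients \cite{SVdB}, but whose existence is a conjecture
even for toric singularities (see \cite{MS}).

This leaves the basic existence problem: which schemes have a weakly
crepant categorical resolution? To our knowledge the answer was not
known for Gorenstein rational singularities, or even for hypersurfaces.

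We settle the problem for quasi-projective schemes in characteristic
zero. Theorem \ref{thm.main} produces a weakly crepant categorical
resolution of every Gorenstein scheme. The scheme need not be reduced or
normal, and its singularities need not be isolated or rational.
Conversely, only Gorenstein schemes have such a resolution (Theorem
\ref{thm.converse}).

The obstacle to an induction on blowups is that the strict transform of
a Gorenstein scheme need not be Gorenstein. We embed $X$ in a smooth
variety $W$ and resolve $\cO_X$ by a differential graded algebra of
vector bundles. We then blow up $W$ along a center on which the Betti
numbers of this complex are constant, and divide the differential of the
minimal complex by the equation of the exceptional divisor. This is the
{\em d\'ecalage transform} of Section \ref{sec.transform}. It respects
both the multiplication and the self-duality of the complex. Theorem
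\ref{thm.technical} compares perfect complexes before and after the
transform. It implies that a weakly crepant resolution descends, once we
remove or add a prescribed number of copies of the derived category of
the center. On the other hand, transforms along the locus where the
total Betti number is largest eventually make the complex acyclic.

Several ingredients are borrowed. The filtration defining the transform
is Deligne's d\'ecalage \cite{Del}, and on the blowup it gives the
operator $L\eta$ of Berthelot and Ogus \cite{BO}, whose multiplicativity
is exploited in \cite{BMS}. Blowups were used to simplify the
differentials of a perfect complex by Hu and Li \cite{HuLi}. The two
cases of Theorem \ref{thm.technical} are modelled on Kuznetsov's
construction \cite{Kuz}, on Orlov's theorem about graded Gorenstein
algebras \cite{Or1}, and on the windows of \cite{BFK,HL}. Building a
resolution by gluing in the centers of successive blowups is the method
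of Kuznetsov and Lunts, which De Deyn \cite{DD} recast in terms of
filtered modules.

\section{Linear categories and crepant embeddings}

\subsection{Standing assumptions}
We fix a field $k$ of characteristic zero. All schemes are
quasi-projective over $k$. Categories are stable and $k$-linear, and may
be regarded as $\infty$-categories or as dg categories. Small categories
are idempotent complete. We write $\Hom$ for the complex of morphisms,
and functors between derived categories are derived. For a scheme $Y$,
the quasi-coherent derived category is $D(Y)$, and
$\Perf Y\subset\Db(Y)\subset D(Y)$ have their usual meaning.

In a semiorthogonal decomposition $\langle\cA,\cB\rangle$ we have
$\Hom(\cB,\cA)=0$. A functor $\sigma\colon\cP\to\cT$ of small categories
extends to the ind-completions, where it has a right adjoint
$\sigma^R\colon\Ind\cT\to\Ind\cP$ which preserves colimits.

\subsection{Weakly crepant resolutions}
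Fix a scheme $X$. An {\em $X$-category} is a small category with an
action of $\Perf X$, and an {\em $X$-functor} is a functor compatible
with the actions; see \cite{Per} for this formalism. Adjoints of
$X$-functors are $X$-functors. Two objects $s,t$ of an $X$-category have
a mapping object $\cH(s,t)\in D(X)$, characterized by
$$\Hom(P,\cH(s,t))=\Hom(P\otimes s,t),\qquad P\in\Perf X.$$
We call an $X$-category {\em proper} if all $\cH(s,t)$ lie in $\Db(X)$.
We call it {\em smooth} if it is smooth over $k$, that is, if its
diagonal bimodule is perfect.

\begin{definition}\label{def.crepant}
A fully faithful $X$-functor $\sigma\colon\cP\to\cT$ is a {\em crepant
embedding} if the map
\begin{equation}\label{eq.crepant}
\sigma^R\colon\Hom(t,\sigma P)\longrightarrow\Hom(\sigma^Rt,P)
\end{equation}
is an isomorphism for all $t\in\cT$ and $P\in\cP$. It is a {\em weakly
crepant resolution} of $\cP$ if in addition $\cT$ is smooth and proper.

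A {\em weakly crepant categorical resolution of $X$} is a weakly crepant
resolution of $\Perf X$. In this case we write $\pi^*=\sigma$ and
$\pi_*=\sigma^R$.
\end{definition}

\begin{remark}
We have $\pi_*\pi^*=\mathrm{id}$, and $\pi_*t=\cH(\pi^*\cO_X,t)$ lies in
$\Db(X)$ for $t\in\cT$. Thus $\Ind\cT$ is a categorical resolution in
the sense of \cite{KL}, and \eqref{eq.crepant} is the crepancy condition
of \cite{Kuz}. In \cite{Kuz} smoothness means being an admissible
subcategory of the derived category of a smooth variety. Our resolutions
of projective schemes will have this property too.
\end{remark}

\begin{lemma}\label{lem.orth}
A fully faithful $X$-functor $\sigma\colon\cP\to\cT$ is crepant if and
only if, for $t\in\Ind\cT$,
$$\Hom(\sigma\cP,t)=0\quad\Longrightarrow\quad\Hom(t,\sigma\cP)=0.$$
In that case \eqref{eq.crepant} is an isomorphism for all
$t\in\Ind\cT$. A composition of crepant embeddings is crepant.
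\end{lemma}
\begin{proof}
Both sides of \eqref{eq.crepant} take colimits in $t$ to limits. So it
is an isomorphism on $\cT$ if and only if it is one on $\Ind\cT$, and
the claim about compositions follows. Every $t\in\Ind\cT$ is an
extension of an object killed by $\sigma^R$ by $\sigma\sigma^Rt$. For
the latter \eqref{eq.crepant} is always an isomorphism. This gives the
criterion.
\end{proof}

\subsection{Adding and removing smooth components}
Call a category {\em geometric} if it is equivalent to an admissible
subcategory of $\Perf Y$ for a smooth projective scheme $Y$. We use the
following known facts.

\begin{theorem}\label{thm.gluing}
Let $\cT=\langle\cA,\cB\rangle$.

(i) \cite[Theorem 3.24]{LS}, \cite[Section 4]{KL} The category $\cT$ is
smooth if and only if $\cA$ and $\cB$ are smooth and the bimodule
$\Hom(\cA,\cB)$ is perfect.

(ii) \cite[Theorem 4.15]{Or2} If $\cA$ and $\cB$ are geometric and all
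$\Hom$ complexes of $\cT$ have finite-dimensional total cohomology, then
$\cT$ is geometric.
\end{theorem}

Suppose that $\cB$ is smooth and that the inclusion of $\cA$ has a right
adjoint $\rho\colon\cT\to\cA$. Then the bimodule in (i) is perfect,
because it is induced from the diagonal bimodule of $\cB$ along
$\rho|_{\cB}$.

\begin{definition}
An $X$-category is {\em elementary} if it is proper and has a finite
semiorthogonal decomposition into $X$-categories of the form $\Perf Z$,
where $Z$ is smooth over $k$ and projective over $X$.
\end{definition}

\begin{lemma}\label{lem.elementary}
Let $\cE$ be elementary. A fully faithful $X$-functor from $\cE$ to a
proper $X$-category $\cT$ has a right adjoint $\cT\to\cE$. Moreover
$\cE$ is smooth, and it is geometric if $X$ is projective.
\end{lemma}
\begin{proof}
Consider first $\Phi\colon\Perf Z\to\cT$. Let $g\colon Z\to X$ be the
structure map and choose a closed embedding $Z\subset\Pro^N_X$. For
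$t\in\cT$ put $G=\Phi^Rt\in D(Z)$. Then
$g_*G(-i)=\cH(\Phi\cO(i),t)$ lies in $\Db(X)$ for all $i$. Beilinson's
resolution of the diagonal builds the direct image of $G$ on $\Pro^N_X$
from the complexes $\Omega^i(i)\boxtimes g_*G(-i)$, $0\le i\le N$. Hence
$G\in\Db(Z)=\Perf Z$.

For general $\cE$ we project away from the components one at a time,
starting with the last. The remaining claims follow from Theorem
\ref{thm.gluing} by induction on the number of components.
\end{proof}

\begin{proposition}\label{prop.addremove}
Let $\cP\subset\cT$ be a weakly crepant resolution and let $\cE$ be
elementary.

(i) If $\cP=\langle\cQ,\cE\rangle$ as $X$-categories, then
$\cT=\langle\cS,\cE\rangle$, and $\cQ\subset\cS$ is a weakly crepant
resolution.

(ii) If $\cQ=\langle\cP,\cE\rangle$ as $X$-categories and the inclusion
of $\cP$ has a right adjoint $\rho\colon\cQ\to\cP$, then $\cQ$ has a
weakly crepant resolution of the form $\cS=\langle\cT,\cE\rangle$.

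In both cases, if $X$ is projective and $\cT$ is geometric, then $\cS$
is geometric.
\end{proposition}
\begin{proof}
(i) The decomposition of $\cT$ exists by Lemma \ref{lem.elementary}. The
category $\cS$ is proper, and it is smooth by Theorem \ref{thm.gluing}.
If $X$ is projective then $\cS$ is smooth and proper over $k$, hence
admissible in $\cT$. Let $s\in\Ind\cS$ satisfy $\Hom(\cQ,s)=0$. Since
also $\Hom(\cE,s)=0$, we have $\Hom(\cP,s)=0$. Lemma \ref{lem.orth}
gives $\Hom(s,\cP)=0$, and in particular $\Hom(s,\cQ)=0$.

(ii) An object of $\cQ$ is the fiber of a map $P\to e[1]$ with
$P\in\cP$ and $e\in\cE$. This identifies $\cQ$ with the $X$-category of
triples $(P,\,e,\,P\to\rho(e)[1])$. Let $\cS$ be the $X$-category of
triples $(t,\,e,\,t\to\rho(e)[1])$ with $t\in\cT$. It contains $\cQ$ as
a full subcategory. We have $\cS=\langle\cT,\cE\rangle$ and
\begin{equation}\label{eq.glue}
\cH(t,e)=\cH(t,\rho(e)),\qquad t\in\cT,\ e\in\cE.
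\end{equation}
So $\cS$ is proper. Smoothness and geometricity follow from Theorem
\ref{thm.gluing} and Lemma \ref{lem.elementary}.

Let $s\in\Ind\cS$ satisfy $\Hom(\cQ,s)=0$. From $\Hom(\cE,s)=0$ we get
$s\in\Ind\cT$. From $\Hom(\cP,s)=0$ we then get $\Hom(s,\cP)=0$.
Finally \eqref{eq.glue} gives $\Hom(s,e)=\Hom(s,\rho(e))=0$ for
$e\in\cE$. Thus $\Hom(s,\cQ)=0$.
\end{proof}

\section{Gorenstein models}
In this section we introduce the class of differential graded schemes in
which the induction takes place, together with the invariant which will
decrease. Explicit complexes are indexed homologically.

\subsection{Models and traces}
\begin{definition}\label{def.model}
A {\em Gorenstein model of codimension $r$} is a pair $(W,K)$. Here $W$
is a smooth irreducible variety and $K=\bigoplus_{i\ge0}K_i$ is a sheaf
of graded-commutative dg $\cO_W$-algebras such that:

(i) $K_0=\cO_W$ and every $K_i$ is locally free of finite rank.

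(ii) Only finitely many homology sheaves of $K$ are nonzero, and all of
them vanish at the generic point of $W$.

(iii) Locally on $W$ there is a chain map $\tau\colon K\to\cO_W[r]$ for
which
$$K\longrightarrow\sHom(K,\cO_W[r]),\qquad x\longmapsto\tau(x\,\cdot\,),$$
is a quasi-isomorphism. We call $\tau$ a {\em trace}.
\end{definition}

Let $D(K)$ be the derived category of dg $K$-modules with quasi-coherent
homology. Its subcategory $\Perf K$ consists of the modules which
locally lie in the thick subcategory generated by $K$, and
$D(K)=\Ind\Perf K$. By (iii) the dual $K^\vee=\sHom(K,\cO_W)$ belongs to
$\Perf K$. On an open set carrying a trace, composition with $\tau$ is
an isomorphism
\begin{equation}\label{eq.trace}
\Hom_K(N,K)\cong\Hom_W(N,\cO_W[r]),\qquad N\in D(K).
\end{equation}

\begin{lemma}\label{lem.start}
Let $X$ be a connected Gorenstein scheme. There are a Gorenstein model
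$(W^0,K^0)$, a closed embedding $X\subset W^0$, and a quasi-isomorphism
of algebras $K^0\to\cO_X$.
\end{lemma}
\begin{proof}
The scheme $X$ is equidimensional. Embed it as a closed subscheme of
codimension $r\ge1$ in an open subset $W^0$ of a projective space. Every
coherent sheaf on $W^0$ is a quotient of a vector bundle. So Tate's
process of freely adjoining generators to kill cycles, in degrees
$1,2,\dots$, gives a resolution $K^0$ of $\cO_X$ satisfying (i) and
(ii). Since $X$ is Gorenstein, the only homology of
$\sHom(K^0,\cO[r])$ is an invertible $\cO_X$-module in degree $0$. A
cycle representing a local generator is a trace.
\end{proof}

From now on we fix $(W^0,K^0)$, so that $\Perf K^0=\Perf X$. A {\em model
over $X$} is a Gorenstein model $(W,K)$ with a projective morphism
$f\colon W\to W^0$ and a map of dg algebras $f^*K^0\to K$. Then
$\Perf K$ is an $X$-category. It is proper, because $f_*$ preserves
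bounded coherent complexes.

\subsection{The Betti index of a model}
\begin{definition}
The {\em Betti index} of $K$ at a point $w\in W$ is
$$\beta(w)=\sum_i\dim_{k(w)}H_i(K\otimes k(w)).$$
As $K$ is perfect over $\cO_W$, this function is upper semicontinuous.
Its maximum is denoted by $\beta(K)$.
\end{definition}

\begin{lemma}\label{lem.minimal}
Suppose $\beta(w)>0$. On an affine neighborhood of $w$ carrying a trace
$\tau$ there is a decomposition of complexes $K=M\oplus C$ with the
following properties.

(i) $C$ is a direct sum of two-term complexes
$V\xrightarrow{\mathrm{id}}V$ of vector bundles.

(ii) $M$ is a complex of free modules in degrees $0,\dots,r$, of total
rank $\beta(w)$. Its differential vanishes at $w$, and $M_0=K_0$.

(iii) The pairing $\tau(xy)$ between $M_i$ and $M_{r-i}$ is perfect.

The stalk of $M$ at $w$ is unique up to isomorphism.
\end{lemma}
\begin{proof}
A quasi-isomorphism between bounded complexes of finite free modules
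whose differentials vanish at $w$ is an isomorphism near $w$, by
Nakayama's lemma. This gives the uniqueness. Spread out a minimal free
resolution of the stalk of $K$ to a complex $M$ on an affine
neighborhood. It is homotopy equivalent to $K$, and the composite
$M\to K\to M$ is an isomorphism near $w$. So $M$ is a summand of $K$
with a contractible complement, which proves (i).

The trace gives a quasi-isomorphism $M\to\sHom(M,\cO[r])$, which is
again an isomorphism near $w$. This proves (iii) and shows that $M_i=0$
for $i>r$. Finally $H_*(K\otimes k(w))$ is a nonzero unital algebra, so
$M_0\ne0$ and therefore $M_0=K_0$.
\end{proof}

We call $M$ the {\em minimal complex} at $w$.

\begin{lemma}\label{lem.ideal}
Let $m\ge\beta(K)$ be a positive integer. There is a nonzero coherent
ideal $J_m(K)\subset\cO_W$ with the following stalks. If $\beta(w)=m$,
the stalk is generated by the entries of the differential of the minimal
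complex at $w$. Otherwise it is the unit ideal.
\end{lemma}
\begin{proof}
The locus $\beta<m$ is open and nonempty. If $\beta(w)=m$, then a nearby
point $w'$ has $\beta(w')=m$ exactly when the differential of $M$
vanishes at $w'$, and then $M$ is also the minimal complex at $w'$. So
near $w$ the ideal generated by the entries has the required stalks.
\end{proof}

\begin{definition}
A {\em permissible center} is a smooth irreducible closed subvariety
$Z\subset W$ on which $\beta$ is constant and nonzero.
\end{definition}

If $Z$ is permissible with ideal $I$, then near each of its points the
minimal complex satisfies $dM\subset IM$. In particular
$dK_1\subset I$, so there is a map of dg algebras $K\to\cO_Z$. For a
model over $X$ it makes $Z$ a projective $X$-scheme.

\section{Blowups and the d\'ecalage transform of a model}
\label{sec.transform}
Let $(W,K)$ be a Gorenstein model of codimension $r$. Let $Z$ be a
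permissible center with ideal $I$ and codimension $c\ge1$. Denote the
blowup along $Z$ by $q\colon W'\to W$, the exceptional divisor by
$\iota\colon E\to W'$, and its projection by $p\colon E\to Z$. Put
$\cO_{W'}(n)=\cO_{W'}(-nE)$, and set $I^n=\cO_W$ for $n\le0$. Recall
that
\begin{equation}\label{eq.blowup}
\omega_{W'/W}=\cO_{W'}(1-c),\qquad q_*\cO_{W'}(n)=I^n\quad(n\ge1-c).
\end{equation}

Let $R=\bigoplus_{n\in\ZZ}I^n$ be the extended Rees algebra. We refer to
$n$ as the weight, and write $u$ for the element $1$ in weight $-1$. The
module $R(n)$ is free on a generator of weight $-n$. We have
$R/(R_{>0})=\cO_Z[u]$, and the complement of the corresponding closed
substack is the blowup:
$$j\colon W'\hookrightarrow[\Spec_WR/\mathbb{G}_m],\qquad
j^*R(n)=\cO_{W'}(n).$$

\begin{definition}[D\'ecalage transform]
Filter $K$ by the subcomplexes
$$F^nK_i=\{x\in I^{n-i}K_i\mid dx\in I^{n-i+1}K_{i-1}\}.$$
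The Leibniz rule gives $F^mK\cdot F^nK\subset F^{m+n}K$. Hence
$\bK=\bigoplus_nF^nK$ is a dg algebra over $R$, graded by weight. The
{\em d\'ecalage transform} of $(W,K)$ along $Z$ is the pair $(W',K')$
with $K'=j^*\bK$.
\end{definition}

\begin{remark}\label{rem.gr}
We have $F^nK=K$ for $n\le0$ and $F^1K=\ker(K\to\cO_Z)$. Thus
$\gr\bK=\bK/u\bK$ lies in nonnegative weights, and $\gr^0\bK=\cO_Z$.
There are maps of dg algebras $\bK\to\cO_Z[u]$ and $q^*K\to K'$. The
composite $q^*K\to K'|_E$ kills $F^1K$, so it factors through the
pullback of $\cO_Z$. For a $K$-module $P$ we write simply $q^*P$ for the
induced $K'$-module.
\end{remark}

\begin{lemma}\label{lem.local}
(i) Near a point of $Z$ with minimal complex $M$, the complex $\bK$ is
the sum of a contractible complex and a complex with terms
$M_i\otimes R(-i)$. Likewise $K'$ is the sum of a contractible complex
and a complex with terms $q^*M_i(-i)$. If $e$ is a local equation of
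$E$, the matrix of the differential of the latter is $q^*d/e$.

(ii) A trace $\tau$ induces a map $\bK\to R(-r)[r]$, which gives a
quasi-isomorphism $\bK\to\sHom_R(\bK,R(-r)[r])$.

(iii) $(W',K')$ is a Gorenstein model of codimension $r$. It is a model
over $X$ if $(W,K)$ is.
\end{lemma}
\begin{proof}
The filtration $F$ is functorial and additive in the underlying complex.
Since $dM\subset IM$, we have $F^nM_i=I^{n-i}M_i$. On a summand
$V\to V$ of $C$ in degrees $i$ and $i-1$, both terms of $F^n$ equal
$I^{n-i+1}V$. This proves (i). It also shows that the $K'_i$ are vector
bundles, and clearly $K'_0=\cO_{W'}$.

We have $\tau(F^nK_r)\subset I^{n-r}$, which defines the map in (ii).
Away from $Z$ we have $\bK=K[u^{\pm1}]$ and the assertion is clear. Near
a point of $Z$, Lemma \ref{lem.minimal}(iii) shows that
$M_i\otimes R(-i)$ and $M_{r-i}\otimes R(i-r)$ pair perfectly into
$R(-r)$. This proves (ii). Restricting to $W'$ gives a trace with values
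in the line bundle $\cO_{W'}(-r)$, and (iii) follows.
\end{proof}

\begin{lemma}\label{lem.drop}
Let $m\ge\beta(K)$ be positive and suppose that $Z$ lies in the zero
locus of $J_m(K)$. Then $\beta(K')\le m$ and
$$J_m(K')=J_m(K)\,\cO_{W'}\otimes\cO_{W'}(E).$$
\end{lemma}
\begin{proof}
Nothing changes away from $Z$. Over a neighborhood of a point of $Z$,
the complex $K'$ is equivalent to a complex of total rank $m$ with
differential $q^*d/e$.
\end{proof}

The next theorem is the technical heart of the paper. The integer
$c-1-r$ plays the role of the discrepancy of the transform, and its sign
determines which of two categories is the larger. The proof occupies
Section \ref{subsec.proof}.

\begin{theorem}\label{thm.technical}
Let $(W,K)$ be a model over $X$ of codimension $r$, and let $(W',K')$ be
its d\'ecalage transform along a permissible center $Z$ of codimension
$c$. There are a crepant embedding $\Perf K\to\cQ$ and an elementary
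$X$-category $\cE$, made up of $|c-1-r|$ copies of $\Perf Z$, with the
following properties.

(i) If $c>r$, then $\Perf K'=\langle\cQ,\cE\rangle$.

(ii) If $c\le r$, then $\cQ=\langle\Perf K',\cE\rangle$, and the
inclusion of $\Perf K'$ has a right adjoint $\cQ\to\Perf K'$.
\end{theorem}

\subsection{Examples}
\begin{example}\label{ex.koszul}
Let $K$ be the Koszul complex of a nonzero section $s$ of a vector
bundle of rank $r$. Then $\beta=2^r$ on the zero locus of $s$, so every
smooth irreducible subvariety of that locus is permissible. The
transform is the Koszul complex of $q^*s/e$. If $Z$ is the whole zero
scheme and $c=r$, then $K'$ is acyclic and $\cQ=\Perf Z$.
\end{example}

\begin{example}
Let $X=\Spec k[x]/(x^n)\subset\A^1$ and let $Z$ be the origin, so that
$c=r=1$. The blowup is trivial, but the transform replaces $x^n$ by
$x^{n-1}$. After $n$ steps the model is acyclic. Each step contributes
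one copy of $\Perf k$, and we obtain a weakly crepant resolution with a
full exceptional collection of length $n$.
\end{example}

\begin{example}
Let $X\subset\A^{10}$ be the variety of skew-symmetric $5\times5$
matrices of rank at most $2$, so that $r=3$. The minimal complex at the
origin has ranks $1,5,5,1$, and its differentials have degrees $2,1,2$.
After the transform along the origin, the middle differential has rank
at least $2$ everywhere. So $\beta$ drops from $12$ to $8$. The two
outer differentials still vanish on $E$. At a general point of $E$ the
homology of $K'$ is $\cO_E$ in degrees $0$ and $2$. Thus even when we
start with a variety, the transform need not be an ordinary scheme.
\end{example}

\subsection{Proof of Theorem \ref{thm.technical}}\label{subsec.proof}
We shall verify several assertions about $\Hom$ complexes locally on
$W$, which is legitimate by Zariski descent. In doing so we assume that
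$W$ is affine and carries a trace. Unless $Z$ is empty, in which case
the assertions are immediate, we also assume that Lemma
\ref{lem.local}(i) applies and that $I$ is generated by a regular
sequence of length $c$. Then $\Perf K$ is the thick subcategory
generated by $K$.

\medskip
{\em Case I: $c>r$.} Put $a=c-1-r\ge0$ and $K'_E=K'|_E$. Locally on $Z$
the complex $K'_E$ is equivalent to one with terms
$M_i\otimes\cO_E(-i)$, where $0\le i\le r$ and $M_0=\cO$. As $p$ is a
$\Pro^{c-1}$-bundle, we get
\begin{equation}\label{eq.vanish}
p_*K'_E=\cO_Z,\qquad p_*K'_E(-l)=0\quad(1\le l\le a).
\end{equation}
Similarly \eqref{eq.blowup} gives $q_*K'=K$. Hence
$q^*\colon\Perf K\to\Perf K'$ is fully faithful.

For $0\le n<a$ define $\Phi_n\colon\Perf Z\to\Perf K'$ by
$$\Phi_nG=K'\otimes\iota_*p^*G(n)=\iota_*(K'_E\otimes p^*G)(n).$$
This is an $X$-functor by Remark \ref{rem.gr}. For a complex $L$ on $E$
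there is a triangle $L(1)[1]\to\iota^*\iota_*L\to L$. So
$\Hom(\Phi_mG,\Phi_nG')$ is the middle term of a triangle whose outer
terms are
\begin{gather*}
\Hom_Z\bigl(G,\,G'\otimes p_*K'_E(n-m)\bigr),\\
\Hom_Z\bigl(G,\,G'\otimes p_*K'_E(n-m-1)\bigr)[-1].
\end{gather*}
By \eqref{eq.vanish} each $\Phi_n$ is fully faithful, and
$\Hom(\Phi_mG,\Phi_nG')=0$ for $m>n$. The images therefore generate an
elementary subcategory $\cE$. By Lemma \ref{lem.elementary} we have
$\Perf K'=\langle\cQ,\cE\rangle$, where $\cQ$ is the right orthogonal of
$\cE$.

We claim that for $t\in D(K')$ and $P\in\Perf K$,
\begin{equation}\label{eq.dual}
q_*\bigl(t(-a)\bigr)=0\quad\Longrightarrow\quad\Hom_{K'}(t,q^*P)=0.
\end{equation}
We may work locally and take $P=K$. The trace on $K'$, the first formula
in \eqref{eq.blowup}, and Grothendieck duality give
\begin{align*}
\Hom_{K'}(t,K')&=\Hom_{W'}(t,\cO(-r)[r])\\
&=\Hom_{W'}(t(-a),\omega_{W'/W}[r])
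=\Hom_W\bigl(q_*(t(-a)),\cO_W[r]\bigr),
\end{align*}
which proves the claim.

By \eqref{eq.vanish}, the objects of $\cE$ satisfy the hypothesis of
\eqref{eq.dual}. Hence $q^*\Perf K\subset\cQ$. To see that this
embedding is crepant, let $t\in\Ind\cQ$ satisfy $\Hom(q^*P,t)=0$ for all
$P$. The cone of $q^*P(-a)\to q^*P$ is an iterated extension of the
objects $\Phi_n(P\otimes_K\cO_Z)$, so it lies in $\cE$. Since
$\Hom(\cE,t)=0$, it follows that $\Hom(q^*P(-a),t)=0$ for all $P$, where
in this paragraph $q^*P(-a)$ is to be read as the twist
$q^*P\otimes\cO_{W'}(-aE)$. By adjunction $q_*(t\otimes\cO_{W'}(aE))=0$.
This is the hypothesis of \eqref{eq.dual}, so $\Hom(t,q^*P)=0$ for all
$P$. Lemma \ref{lem.orth} finishes Case I.

\medskip
{\em Case II: $c\le r$.} Put $b=r+1-c\ge1$. Let $\cG$ be the derived
category of weight-graded dg $\bK$-modules with quasi-coherent homology.
For $N\in\cG$, let $F^nN\in D(K)$ be the part of weight $n$. Let
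$\gr^nN$ be the cone of $u\colon F^{n+1}N\to F^nN$. It is a module over
$\gr^0\bK$, that is, an object of $D(Z)$. All the functors below commute
with the action of $\Perf K$, and hence with that of $\Perf X$.

Let $\cG^+\subset\cG$ consist of the modules with $\gr^nN=0$ for $n<0$.
Given a dg module $N$, define $N^+$ by $F^nN^+=F^{\max(n,0)}N$. In
weights $\le0$ the element $u$ acts as the identity, and the action of
$\bK$ is induced by the inclusions among the $F^nK$. This construction
is exact and idempotent and comes with a map $N^+\to N$. It is right
adjoint to the inclusion $\cG^+\subset\cG$. Therefore
$j^*\colon\cG^+\to D(K')$ has the right adjoint
$$\lambda H=(j_*H)^+,\qquad F^n\lambda H=q_*H(n)\quad(n\ge0).$$
The functor $j^*$ kills every module which vanishes in all large
weights. Hence $j^*\lambda=\mathrm{id}$ and $\lambda$ is fully faithful.

Let $\cE\subset\cG^+$ consist of the modules $N$ such that $F^nN=0$ for
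$n\ge b$ and all $\gr^nN$ are perfect on $Z$. Since $j^*\cE=0$, we can
define
$$\cQ=\langle\lambda\Perf K',\ \cE\rangle\subset\cG^+.$$
The following two lemmas complete the proof.

\begin{lemma}\label{lem.E}
The category $\cE$ is elementary, with $b$ components equivalent to
$\Perf Z$. The functor $\lambda\colon\Perf K'\to\cQ$ has a right
adjoint.
\end{lemma}
\begin{proof}
For $G\in D(Z)$ let $\Delta_nG=G\otimes\cO_Z[u](-n)$, viewed as a
$\bK$-module. It equals $G$ in weights $\le n$ and vanishes in higher
weights. If $\gr^mN=0$ for all $m<n$, then
\begin{equation}\label{eq.delta}
\Hom(N,\Delta_nG)=\Hom_Z(\gr^nN,G).
\end{equation}
Indeed, extension of scalars to $\cO_Z[u]$ does not change $\gr^mN$ for
$m\le n$, by Remark \ref{rem.gr}. Graded $\cO_Z[u]$-modules are filtered
objects of $D(Z)$, and for these the formula is clear.

By \eqref{eq.delta}, each $\Delta_n$ is fully faithful and
$\Hom(\Delta_mG,\Delta_nG')=0$ for $m>n$. It also provides a map
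$N\to\Delta_n\gr^nN$ which removes the lowest graded piece of $N$.
Repeating this gives
$$\cE=\langle\Delta_0\Perf Z,\dots,\Delta_{b-1}\Perf Z\rangle.$$

We next choose other generators. For $0\le n<b$ let $\nabla_n$ be the
right adjoint of $\gr^n\colon\cG^+\to D(Z)$. Testing against the modules
$L\otimes\bK(-m)$ with $L\in\Perf W$ shows that
$$F^m\nabla_nG=\sHom_Z(\gr^{n-m}\bK,G)\qquad(m\ge0)$$
as complexes on $W$. Let $G$ be perfect. By Lemma \ref{lem.local}(i)
these complexes are bounded and coherent. They vanish for $m>n$, and the
case $m=n$ shows that the counit $\gr^n\nabla_nG\to G$ is an
isomorphism. So $\nabla_nG$ lies in $\cE$ and agrees with $\Delta_nG$
modulo the images of $\Delta_0,\dots,\Delta_{n-1}$. Hence the objects
$\nabla_nG$ generate $\cE$. Since $\cH(N,\nabla_nG)=\cH(\gr^nN,G)$, the
category $\cE$ is proper, and thus elementary.

Finally let $H\in\Perf K'$. Base change to $u=0$ gives
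$\gr^n\lambda H=p_*\iota^*H(n)$ in $D(Z)$ for $n\ge0$. Therefore
\begin{align*}
\Hom(\lambda H,\nabla_nG)&=\Hom_{W'}\bigl(H,\,\iota_*p^!G(-n)\bigr)\\
&=\Hom_{K'}\bigl(H,\,(K')^\vee\otimes\iota_*p^!G(-n)\bigr).
\end{align*}
The last module is perfect over $K'$, because $(W',K')$ is a Gorenstein
model. So $H\mapsto\Hom(\lambda H,N)$ is representable in $\Perf K'$ for
$N=\nabla_nG$. It is also representable for $N\in\lambda\Perf K'$, and
hence for all $N\in\cQ$.
\end{proof}

\begin{lemma}\label{lem.window}
The functor $\sigma P=P\otimes_K\bK$ is a crepant embedding of
$\Perf K$ in $\cQ$.
\end{lemma}
\begin{proof}
We have $\sigma P\in\cG^+$, $\Hom(\sigma P,N)=\Hom_K(P,F^0N)$ and
$F^0\sigma P=P$. Thus $\sigma$ is fully faithful. Also
$j^*\sigma P=q^*P$ is perfect.

To show that $\sigma P\in\cQ$ we check that the fiber of
$\sigma P\to\lambda q^*P$ lies in $\cE$. Work locally and take $P=K$. In
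weight $n\ge0$ this map is made up of the maps
$$M_i\otimes I^{n-i}\longrightarrow M_i\otimes q_*\cO_{W'}(n-i),
\qquad0\le i\le r.$$
Their fibers are bounded and coherent. For $n\ge b$ we have
$n-i\ge1-c$, so the fibers vanish by \eqref{eq.blowup}.

It remains to prove that
$$F^0\colon\Hom(N,\sigma P)\longrightarrow\Hom_K(F^0N,P)$$
is an isomorphism for $N\in\cQ$. Again work locally and take $P=K$.
Compose with the trace on both sides. By Lemma \ref{lem.local}(ii) and
\eqref{eq.trace} the map becomes, up to a shift,
\begin{equation}\label{eq.final}
F^0\colon\Hom_R(N,R(-r))\longrightarrow\Hom_W(F^0N,\cO_W),
\end{equation}
where $\Hom_R$ denotes maps of weight zero. This map depends only on the
graded $R$-module underlying $N$. For $N=R(-i)$ with $0\le i\le r$ it is
the identity map $I^{i-r}=\cO_W\to\cO_W$. So it suffices to show that
the generators of $\cQ$ lie, as $R$-modules, in the thick subcategory
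generated by $R,R(-1),\dots,R(-r)$.

Consider $\Delta_nG$ with $0\le n<b$. As $Z$ is affine we may take
$G=\cO_Z$. The generators of $I$, placed in weight $1$, form a regular
sequence in $R$ with quotient $\cO_Z[u]$. So the Koszul resolution of
$\Delta_n\cO_Z$ involves only the $R(-i)$ with
$$0\le n\le i\le n+c\le r.$$

Consider $\lambda H$. Its underlying $R$-module is obtained by applying
the exact functor $(j_*-)^+$ to the underlying object of $\Perf W'$.
Since $W'$ is closed in $\Pro^{c-1}_W$, the line bundles $\cO_{W'}(-i)$
with $0\le i\le c-1$ generate $\Perf W'$ as a thick subcategory. For
these $i$, formula \eqref{eq.blowup} gives
$(j_*\cO_{W'}(-i))^+=R(-i)$. As $c-1\le r$, this proves the lemma and
Theorem \ref{thm.technical}.
\end{proof}

\section{Existence of weakly crepant resolutions}
To choose the centers we use Hironaka's principalization in the
following form. It is the case of order reduction for marked ideals in
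which the marking is $1$ and the boundary is empty.

\begin{theorem}\cite[Theorem 3.69]{Kol}\label{thm.hironaka}
Let $J$ be a nonzero ideal on a smooth irreducible variety $W$. There is
a finite sequence of blowups $W_{l+1}\to W_l$, with $W_0=W$, smooth
centers $Z_l$ and exceptional divisors $E_{l+1}$, with the following
property. Put $J^{(0)}=J$ and
$$J^{(l+1)}=J^{(l)}\cO_{W_{l+1}}\otimes\cO(E_{l+1}).$$
Then each $Z_l$ lies in the zero locus of $J^{(l)}$, and the last ideal
is the unit ideal. The sequence commutes with smooth pullback, up to
omitting empty centers.
\end{theorem}

Centers of codimension one are allowed. We blow up a disconnected center
one component at a time.

\begin{theorem}[Weakly crepant resolution of Gorenstein schemes]
\label{thm.main}
Let $X$ be a quasi-projective Gorenstein scheme over a field of
characteristic zero. There are a smooth and proper $X$-category $\cT$
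and $\Perf X$-linear functors
$$\pi^*\colon\Perf X\to\cT,\qquad\pi_*\colon\cT\to\Db(X),$$
such that $\pi_*\pi^*=\mathrm{id}$ and
$$\Hom(\pi^*P,t)\cong\Hom(P,\pi_*t),\qquad
\Hom(t,\pi^*P)\cong\Hom(\pi_*t,P),$$
naturally in $P\in\Perf X$ and $t\in\cT$.

The functor $\pi^*$ becomes an equivalence after base change to the
smooth locus of $X$. If $X$ is projective, then $\cT$ is an admissible
subcategory of the derived category of a smooth projective scheme.
\end{theorem}

\begin{proof}
We may assume that $X$ is connected. Start from the model $(W^0,K^0)$ of
Lemma \ref{lem.start}, of codimension $r$.

Let $(W,K)$ be any model over $X$ with $m=\beta(K)>0$. Apply Theorem
\ref{thm.hironaka} to $J_m(K)$. The first center is permissible, because
$\beta=m$ on it. By Lemma \ref{lem.drop}, the transform $K'$ has
$\beta(K')\le m$, and $J_m(K')$ is the next ideal in the sequence. Thus
all the centers are permissible for the successive transforms. At the
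end of the sequence $J_m$ is the unit ideal, which means that
$\beta<m$. Repeating this at most $\beta(K^0)$ times gives a finite
chain of d\'ecalage transforms
$$(W^0,K^0),\ (W^1,K^1),\ \dots,\ (W^N,K^N)$$
with $\beta(K^N)=0$.

The complex $K^N$ is acyclic. So $\Perf K^N=0$, and this category has
the weakly crepant resolution $\cT^N=0$. Suppose that $\cT^{l+1}$ is a
weakly crepant resolution of $\Perf K^{l+1}$. Theorem
\ref{thm.technical} gives a crepant embedding $\Perf K^l\to\cQ$.
Proposition \ref{prop.addremove} gives a weakly crepant resolution
$\cQ\to\cT^l$. By Lemma \ref{lem.orth} the composite is a weakly crepant
resolution of $\Perf K^l$. Descending induction produces the required
category $\cT=\cT^0$. If $X$ is projective, Proposition
\ref{prop.addremove} shows that every $\cT^l$ is geometric.

It remains to consider the smooth locus $X^\circ$, which we may assume
to be nonempty. Let $U$ be the complement of $X\smallsetminus X^\circ$
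in $W^0$. On $X^\circ$ the minimal complexes of $K^0$ are Koszul
complexes, so $\beta=2^r$ there. Hence the rounds with $m>2^r$ do not
modify $U$, and at the start of the round with $m=2^r$ the ideal $J_m$
restricts on $U$ to the ideal of $X^\circ$. Locally this is a smooth
pullback of the ideal of the origin in $\A^r$. For that ideal the only
possible sequence is the single blowup of the origin. So over $U$ each
component $V$ of $X^\circ$ is blown up exactly once. Afterwards the
model is acyclic over $U$ by Example \ref{ex.koszul}, and no further
center lies over $U$.

Base change to $V$ preserves semiorthogonal decompositions of
$X$-categories \cite[Section 3]{Per}. It kills every category $\cE$ that
we added or removed, except at the step where $V$ is blown up. There
$c=r$, and we added one component, whose base change is $\Perf V$. So
$\cT_V\simeq\Perf V$ as a $V$-category. The functor $\pi^*$ becomes the
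tensor product with a perfect complex $L$ satisfying
$L^\vee\otimes L\cong\cO_V$, and this is an equivalence.
\end{proof}

\section{Serre functors and the Gorenstein condition}
For a projective variety, crepancy can be expressed by saying that
pullback commutes with Serre functors. The same holds for our
resolutions.

\begin{corollary}
Let $X$ be a projective Gorenstein scheme of pure dimension $n$. Then
$\Perf X$ embeds in a geometric category $\cT$ whose Serre functor
$S_{\cT}$ satisfies
$$S_{\cT}\pi^*P\cong\pi^*(P\otimes\omega_X[n]),\qquad P\in\Perf X.$$
\end{corollary}
\begin{proof}
Take $\cT$ from Theorem \ref{thm.main}. The two adjunctions and Serre
duality on $X$ give
$$\Hom(t,\pi^*(P\otimes\omega_X[n]))=\Hom(P,\pi_*t)^*
=\Hom(\pi^*P,t)^*.\qedhere$$
\end{proof}

\begin{remark}
Strong crepancy in the sense of \cite{Kuz} prescribes the Serre functor
on all of $\cT$. We do not claim that our resolutions are strongly
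crepant or minimal. Nor do we claim that they embed in the derived
category of a resolution of $X$ itself, as those of \cite{Ab1} do. Such
an embedding compatible with $\pi^*$ is impossible when the
singularities are not rational.
\end{remark}

Our last result shows that the hypothesis of Theorem \ref{thm.main}
cannot be weakened.

\begin{theorem}\label{thm.converse}
If $X$ has a weakly crepant categorical resolution in the sense of
Definition \ref{def.crepant}, then $X$ is Gorenstein.
\end{theorem}
\begin{proof}
The functor $\pi_*\colon\Ind\cT\to D(X)$ preserves colimits, so it has a
right adjoint $\pi^!$. Taking right adjoints in
$\pi_*\pi^*=\mathrm{id}$ gives $\pi_*\pi^!=\mathrm{id}$. Let $x\in X$ be
a closed point, and put $A=\pi^!k(x)$ and $B=\pi^*\cO_X$. By Lemma
\ref{lem.orth},
$$\Hom(A,B)=\Hom_X(k(x),\cO_X).$$

Since $\cT$ is smooth, the identity functor of $\Ind\cT$ is obtained by
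finitely many shifts, cones and retracts from functors
$\Hom(t,-)\otimes_ks$ with $s,t\in\cT$. Hence $\Hom(A,B)$ is obtained in
the same way from complexes
$$\Hom_k\bigl(\Hom(t,A),\Hom(s,B)\bigr).$$
By properness, $\Hom(t,A)=\Hom_X(\pi_*t,k(x))$ has no cohomology in
sufficiently negative degrees, and $\Hom(s,B)$ has bounded cohomology.
So these complexes have no cohomology in large degrees. It follows that
$\Ext^i(k(x),\cO_X)=0$ for $i\gg0$, and the local ring $\cO_{X,x}$ is
Gorenstein.
\end{proof}

\begin{thebibliography}{SVdB}

\bibitem[Ab1]{Ab1}
Roland Abuaf, {\em Wonderful resolutions and categorical crepant
resolutions of singularities}, J. Reine Angew. Math. \textbf{708}
(2015), 115--141.

\bibitem[Ab2]{Ab2}
Roland Abuaf, {\em Categorical crepant resolutions for quotient
singularities}, Math. Z. \textbf{282} (2016), 679--689.

\bibitem[BFK]{BFK}
Matthew Ballard, David Favero, and Ludmil Katzarkov, {\em Variation of
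geometric invariant theory quotients and derived categories}, J. Reine
Angew. Math. \textbf{746} (2019), 235--303.

\bibitem[BO]{BO}
Pierre Berthelot and Arthur Ogus, {\em Notes on crystalline cohomology},
Princeton University Press, Princeton, NJ, 1978.

\bibitem[BMS]{BMS}
Bhargav Bhatt, Matthew Morrow, and Peter Scholze, {\em Integral $p$-adic
Hodge theory}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{128}
(2018), 219--397.

\bibitem[CGG]{CGG}
Warren Cattani, Franco Giovenzana, Luca Giovenzana, Pablo Magni, Luigi
Martinelli, Laura Pertusi, and Jieao Song, {\em Kernels of categorical
resolutions of nodal singularities}, Rend. Circ. Mat. Palermo (2)
\textbf{72} (2023).

\bibitem[DD]{DD}
Timothy De Deyn, {\em Categorical resolutions of filtered schemes},
preprint (2023).

\bibitem[Del]{Del}
Pierre Deligne, {\em Th\'eorie de Hodge II}, Publ. Math. Inst. Hautes
\'Etudes Sci. \textbf{40} (1971), 5--57.

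\bibitem[HL]{HL}
Daniel Halpern-Leistner, {\em The derived category of a GIT quotient},
J. Amer. Math. Soc. \textbf{28} (2015), 871--912.

\bibitem[HuLi]{HuLi}
Yi Hu and Jun Li, {\em Derived resolution property for stacks, Euler
classes and applications}, Math. Res. Lett. \textbf{18} (2011),
677--690.

\bibitem[Kol]{Kol}
J\'anos Koll\'ar, {\em Lectures on resolution of singularities}, Annals
of Mathematics Studies, vol. 166, Princeton University Press, Princeton,
NJ, 2007.

\bibitem[Kuz]{Kuz}
Alexander Kuznetsov, {\em Lefschetz decompositions and categorical
resolutions of singularities}, Selecta Math. (N.S.) \textbf{13} (2008),
661--696.

\bibitem[KL]{KL}
Alexander Kuznetsov and Valery Lunts, {\em Categorical resolutions of
irrational singularities}, Int. Math. Res. Not. (2015), no.~13,
4536--4625.

\bibitem[KS]{KS}
Alexander Kuznetsov and Evgeny Shinder, {\em Categorical absorptions of
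singularities and degenerations}, \'Epijournal G\'eom. Alg\'ebrique,
special volume in honour of Claire Voisin.

\bibitem[LS]{LS}
Valery Lunts and Olaf Schn\"urer, {\em Smoothness of equivariant derived
categories}, Proc. Lond. Math. Soc. (3) \textbf{108} (2014),
1226--1276.

\bibitem[MS]{MS}
Aimeric Malter and Artan Sheshmani, {\em Non-commutative crepant
resolutions for (almost) simplicial toric algebras}, arXiv:2602.21802.

\bibitem[Or1]{Or1}
Dmitri Orlov, {\em Derived categories of coherent sheaves and
triangulated categories of singularities}, Algebra, arithmetic, and
geometry, Vol. II, Progr. Math., vol. 270, Birkh\"auser, Boston, 2009,
503--531.

\bibitem[Or2]{Or2}
Dmitri Orlov, {\em Smooth and proper noncommutative schemes and gluing
of DG categories}, Adv. Math. \textbf{302} (2016), 59--105.

\bibitem[Per]{Per}
Alexander Perry, {\em Noncommutative homological projective duality},
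Adv. Math. \textbf{350} (2019), 877--972.

\bibitem[\v{S}VdB]{SVdB}
\v{S}pela \v{S}penko and Michel Van den Bergh, {\em Non-commutative
resolutions of quotient singularities for reductive groups}, Invent.
Math. \textbf{210} (2017), 3--67.

\bibitem[VdB]{VdB}
Michel Van den Bergh, {\em Non-commutative crepant resolutions}, The
legacy of Niels Henrik Abel, Springer, Berlin, 2004, 749--770.

\end{thebibliography}
\end{document}
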